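\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Alg}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\td}{d_{\mathrm{tr}}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\one}{\mathbf{1}}
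\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Efficient Agnostic Tomography of Mixed Bosonic Gaussian States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study agnostic tomography of mixed bosonic Gaussian states. A learner receives copies of an arbitrary state $\rho$ on $n$ modes, at trace distance $\opt$ from some Gaussian state, and has to output a Gaussian state close to $\rho$. Efficient algorithms were known for exactly Gaussian inputs and for a pure Gaussian ansatz. For a mixed ansatz, we know of no earlier efficient algorithm whose error is bounded in terms of $\opt$ alone.

Our main result is a polynomial time algorithm with error $O(\opt\log(1/\opt))$, independent of the number of modes, the temperature and the squeezing. It measures one copy at a time. The problem contains the robust learning of a classical Gaussian, and our error matches the best that polynomial time algorithms are known to achieve there. The approach adapts an idea of Chen, Li and Moitra from learning with untrusted batches: bound moments against $\ell_\infty$-type test functions by means of a semidefinite relaxation. For us the batch consists of photons and the test functions are matrices of bounded operator norm.

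The algorithm counts photons, and we prove that some non-Gaussian operation is needed. With Gaussian operations alone, even reaching constant error takes $2^{\Omega((\opt^2 n)^{1/3})}$ copies.
\end{abstract}

\section{Introduction}

Agnostic tomography \cite{GIKL24,CGYZ24} is the task of fitting a simple ansatz to a quantum state that need not obey it. We consider the task for the standard ansatz of quantum optics:
\begin{enumerate}
\item[(a)] There is an unknown Gaussian state $\sigma$ on $n$ bosonic modes. It may be mixed, displaced and squeezed, and its modes may have very different temperatures.
\item[(b)] We are given copies of a state $\rho$ at trace distance $\opt$ from $\sigma$. Nothing else is assumed about $\rho$, which may even have infinite energy.
\end{enumerate}
The question is: \emph{Can we efficiently find a Gaussian state whose distance from $\rho$ is controlled by $\opt$ alone?}

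A Gaussian state is determined by its first two moments, and for $\opt=0$ it is enough to estimate them. This breaks down as soon as $\opt>0$. If a source emits the vacuum with probability $0.99$ and a very bright pulse otherwise, then the Gaussian state with the same moments is almost orthogonal to the true one. Mixed states are the relevant case in practice, since loss and thermal noise destroy purity.

Efficient agnostic tomography has mostly been developed for pure ansatz classes. Arulandu, Diakonikolas, Kane and Li \cite{ADKL25} single out mixed classes as a central open problem, and solve the case of products of qubits. For bosons, Arulandu, Chen, Chen, Li and Ma \cite{ACCLM26} recently treated the pure Gaussian ansatz. To our knowledge the mixed Gaussian ansatz has remained open.

\subsection{Our Results}

Our main result answers the question for the whole class. The parameter $E$ bounds the energy of the Gaussian states that we compete with.

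\begin{thm}[See Theorem~\ref{thm:main} for formal statement]
There is an algorithm that uses $\poly(n,1/\eta,\log\log E)$ copies of $\rho$, runs in time $\poly(n,1/\eta,\log E)$, and outputs a Gaussian state within trace distance
\[O(\opt\log(1/\opt))+\eta\]
of $\rho$. It does not need to know $\opt$, and it acts on one copy at a time.
\end{thm}

\noindent A smaller error would give a quantum algorithm that beats the statistical query lower bound for robustly learning a classical Gaussian (Remark~\ref{rem:classical}).

Gaussian measurements turn a Gaussian state into classical Gaussian data, so one might hope to get by with them and with classical robust statistics. They are enough when $\opt=0$. Our second result shows that they fail badly otherwise.

\begin{thm}[See Theorem~\ref{thm:lower} for formal statement]
Consider adaptive protocols built from Gaussian operations on any number of copies. Achieving error less than $1/5$ whenever $\opt\le\eps$ takes $2^{\Omega((\eps^2n)^{1/3})}$ copies.
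\end{thm}

\noindent So any Gaussian protocol with polynomially many copies has approximation ratio $\tilde\Omega(\sqrt n)$.

\subsection{Our Techniques}

Chen, Li and Moitra \cite{CLM19} observed that robust mean estimation can be steered towards a chosen norm by choosing the test functions against which moments are bounded. For the untrusted batches of Qiao and Valiant \cite{QV18} they replaced Euclidean unit vectors by vectors of unit $\ell_\infty$ norm, and handled the resulting intractable family of constraints through a semidefinite relaxation.

We apply this idea to a family of noncommuting test functions. Classical robust statistics learns most of a Gaussian state. What it misses is the distribution of photons among the nearly empty modes. We show that the test functions for this part are the Hermitian matrices $A$ with $\norm{A}\le1$ and $\tr(A^2G)\le1$, where $G$ is the matrix of mean photon numbers. We prove a Grothendieck-type inequality for this set, which lets us find a test whose variance is too large. There is no dataset from which outliers could be deleted, so we remove them by measuring that test coarsely on every later copy and postselecting.

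\subsection{Related Work}

For exactly Gaussian bosonic states, efficient tomography is due to Mele et al.\ \cite{MMB24}, and the optimal number of copies was found in \cite{CFG26}. The adaptive unsqueezing in Lemma~\ref{lem:frame}, with its $\log\log E$ rounds, is an idea of Bittel et al.\ \cite{BMEM25}; see also \cite{CGYZ26}. A polynomial separation between Gaussian and non-Gaussian protocols for exactly Gaussian inputs appears in \cite{CMF26}. The robustness guarantees of \cite{MMB24,SREW26} concern the Gaussian state that has the same moments as $\rho$. As the example above shows, its distance from $\rho$ is not controlled by $\opt$.

The closest works are \cite{ACCLM26} and \cite{ADKL25}. The former connects bosonic agnostic tomography with robust statistics in Euclidean space, and our first stage relies on that connection. We do not claim to improve its guarantees for a pure ansatz. The latter reduces products of qubits to classical binary product distributions, which it learns through a convex relaxation of a mean-dependent family of tests. Our family is a matrix analogue of theirs. Their reduction finds a good basis for each qubit and then measures in it. In our setting the eigenbasis of $G$ is global, and it is itself the hard thing to learn.

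The filter comes from \cite{DKK16}. It was combined with degree-two relaxations for untrusted batches in \cite{JO20,CLM20}. Postselection is used to improve an input state in stabilizer bootstrapping \cite{CGYZ24}. We also borrow the quantum union bound \cite{Gao15,OV22}, the truncation step of Naor, Regev and Vidick \cite{NRV14}, and the method of differentiating a state along a path of covariance matrices \cite{BMEL24}. The lower bound uses moment-matching priors, as in \cite{WY16}.

\subsection{Organization}

Section~\ref{sec:overview} is an informal outline. Section~\ref{sec:prelim} fixes notation and the model and proves the moment bounds we need. Section~\ref{sec:cold} treats states close to a cold thermal state, and Section~\ref{sec:general} reduces the general problem to that case. Section~\ref{sec:sdp} analyzes the semidefinite relaxation. Section~\ref{sec:lower} proves the lower bound.

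\section{High-Level Argument}\label{sec:overview}

\subsection{What Heterodyne Detection Misses}

Heterodyne outcomes from $\rho$ are corrupted samples from a classical Gaussian. After a few rounds of unsqueezing they reveal the covariance matrix of $\sigma$ to relative Frobenius error $O(\opt\log(1/\opt))$. This is not enough. The vacuum and the thermal state with $1/n$ photons per mode have covariance matrices at Frobenius distance $O(n^{-1/2})$, yet their trace distance is at least $1/2$.

We show that this is the only kind of obstruction. In the frame suggested by the estimate, $\sigma$ is close to a known state on the hot modes, tensored with an unknown thermal state $\tau_G$ on the cold modes. Here $0\preceq G\preceq I$.

\subsection{Photons as a Batch}

Suppose $G$ is diagonal with trace $k\ge1$. Counting photons in $\tau_G$ resembles drawing a batch of about $k$ samples from the distribution $G/k$. The natural tests are then the vectors $v/\sqrt k$ with $v\in\{\pm1\}^n$, as in \cite{CLM19}. For general $G$ we use
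\[\calT(G)=\{A=A^\dagger:\ \norm{A}\le1,\ \tr(A^2G)\le1\}.\]
A matrix $A$ stands for the observable that sums its eigenvalues over all photons. Two facts make this the right family. These observables have exponential tails on a constant scale (Lemma~\ref{lem:moments}). And two thermal states that agree on their means are close in trace distance (Lemma~\ref{lem:distance}).

\subsection{Searching for a Moment-Bounded State}

Let $\tG$ be the current estimate of $G$. If every test in $\calT(\tG)$ has nearly the variance that $\tau_{\tG}$ predicts, then $\tG$ is accurate. Otherwise the relaxation finds a test with excess variance. That test has a tail event which is far more likely under the input than under $\sigma$, and we project the event away.

The successive projections do not commute, and each of them disturbs $\sigma$. We make each one at least $\eps^{-2}$ times more likely to reject the input than to reject $\sigma$, where $\eps\ge\opt$. The total disturbance is then $O(\eps)$, however many projections are used.

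\section{Technical Preliminaries}\label{sec:prelim}

\subsection{Notation}

Background on Gaussian states can be found in \cite{Ser17}.
\begin{itemize}[leftmargin=*]
\item $\norm{\cdot}$, $\norm{\cdot}_F$ and $\norm{\cdot}_1$ are the operator, Frobenius and trace norms, and $\td(\rho,\sigma)=\frac12\norm{\rho-\sigma}_1$. For $\Sigma\succ0$ put $\norm{\Delta}_\Sigma=\norm{\Sigma^{-1/2}\Delta\Sigma^{-1/2}}_F$ and $|x|_\Sigma=|\Sigma^{-1/2}x|$. If $\norm{\Sigma-\Sigma'}_{\Sigma'}\le\frac12$, the norms defined by $\Sigma$ and $\Sigma'$ agree up to a factor of $2$.

\item $C$ denotes an absolute constant that may change from line to line, and $\eps_0$ a sufficiently small one. Throughout, $\eps\le\eps_0$ and $L=\ln(1/\eps)$.

\item The quadratures $R=(q_1,\dots,q_n,p_1,\dots,p_n)$ satisfy $[R_j,R_k]=i\Omega_{jk}$, and $a_j=(q_j+ip_j)/\sqrt2$. We write $\sigma(m,V)$ for the Gaussian state with mean $m$ and covariance matrix $V$, scaled so that the vacuum has $V=I$. It exists exactly when $V+i\Omega\succeq0$, and then we call $V$ \emph{valid}. A valid $V$ satisfies $V\succeq\Omega V^{-1}\Omega^\top$.

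\item Every $V\succ0$ has a Williamson form $SDS^\top$, with $S$ symplectic and $D=\mathrm{diag}(\nu_1,\dots,\nu_n,\nu_1,\dots,\nu_n)$. Affine symplectic maps are implemented by Gaussian unitaries. Heterodyne detection of $\sigma(m,V)$ returns a sample from $\calN(m,(V+I)/2)$.

\item For a Hermitian $n\times n$ matrix $A=A_1+iA_2$, let $\hat A=\sum_{jk}A_{jk}a_j^\dagger a_k$ and $\bA=\left(\begin{smallmatrix}A_1&-A_2\\A_2&A_1\end{smallmatrix}\right)$. The matrices $\bA$ are exactly the real symmetric matrices that commute with $\Omega$. After an interferometer, $\hat A$ is the sum of the photon numbers weighted by the eigenvalues of $A$. It commutes with the total photon number $\hat I$.

\item For $G\succeq0$, the \emph{thermal state} with occupation matrix $G$ is $\tau_G=\sigma(0,I+2\bG)$. With $\calT(G)$ as in Section~\ref{sec:overview}, put
\[v_G(A)=\tr(A^2G)+\tr(AGAG),\qquad \norm{\Delta}_{\calT(G)}=\max_{A\in\calT(G)}|\tr(A\Delta)|.\]
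\end{itemize}

\subsection{The Model}

\begin{defn}
For $E\ge4$ let $\calG_E=\{\sigma(m,V):\norm{V}\le E,\ |m|^2\le E\}$. For a state $\rho$ on $n$ modes let $\opt=\min_{\sigma\in\calG_E}\td(\rho,\sigma)$.
\end{defn}

The learner may use Gaussian unitaries, heterodyne detection, photon counting and \emph{threshold measurements}. The last are the two-outcome projective measurements that ask whether $\hat A$ lies in a given interval. As usual for continuous variables, we treat these operations, and arithmetic on real numbers, as exact and of unit cost. The first threshold measurement on each copy will cap its photon number at a polynomial, so all later ones act on a space of polynomially many qubits.

\subsection{Gaussian Toolkit}

We use two known results. The first is classical.

\begin{fact}[\cite{DKK16,DKK17}; see {\cite[Chapter 4]{DK23}}]\label{fact:robust}
Given $\eps$ and $\poly(d,1/\eps,\log(1/\gamma))$ samples from a distribution within total variation distance $\eps$ of $\calN(\mu,\Sigma)$ on $\R^d$, where $\Sigma\succ0$, one can compute $\mu',\Sigma'$ such that, with probability $1-\gamma$,
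\[\norm{\Sigma-\Sigma'}_{\Sigma'}+|\mu-\mu'|_{\Sigma'}\le C\eps L.\]
The time is polynomial in the number of samples and the logarithm of the condition number of $\Sigma$.
\end{fact}

The second is the formula for the quantum Fisher information of Gaussian states, combined with the bound of trace distance by Bures angle.

\begin{fact}[\cite{Mon13,BBP15}]\label{fact:fisher}
Let $m_t=m_0+tz$ and $V_t=V_0+t\Delta$, with $V_t+i\Omega\succ0$ for $t\in[0,1]$. Then $\td(\sigma(m_0,V_0),\sigma(m_1,V_1))\le\frac12\int_0^1\sqrt{J_t}\,dt$, where
\[J_t=2|z|_{V_t}^2+\sup_{B}\frac{\tr(B\Delta)^2}{2\tr\big(B(V_t+i\Omega)B(V_t-i\Omega)\big)}\]
and $B$ ranges over nonzero real symmetric matrices.
\end{fact}

Take $\Delta=0$ and use continuity in $V$. For every valid $V$ and every $\Xi\succeq0$ we get
\begin{equation}\label{eq:shift}
\td(\sigma(z,V),\sigma(0,V))\le|z|_V/\sqrt2,\qquad \td(\sigma(0,V+\Xi),\sigma(0,V))\le\tfrac12\sqrt{\tr(V^{-1}\Xi)}.
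\end{equation}
The second bound follows from the first because $\sigma(0,V+\Xi)=\E\,\sigma(z,V)$ for $z\sim\calN(0,\Xi/2)$.

\subsection{Nearly Thermal States Have Bounded Moments}

Any covariance matrix can be written uniquely as $V=I+2(\bG+\bU)$, where $\bG$ commutes with $\Omega$ and $\bU$ anticommutes with it. The matrix $I+2\bG=\frac12(V+\Omega V\Omega^\top)$ is valid and commutes with $\Omega$, so $G\succeq0$.

\begin{defn}
The state $\sigma(m,V)$ is \emph{$\beta$-nearly thermal with occupation matrix $G$} if $V\preceq3I$, $\norm{\bU}_F\le\beta$ and $|m|^2\le2\beta^2$. In that case $0\preceq G\preceq I$.
\end{defn}

\begin{lem}\label{lem:moments}
Let $\sigma$ be $\beta$-nearly thermal with $\beta\le1/10$, let $\norm{A}\le1$, and let $X$ be the outcome of measuring $\hat A$ on $\sigma$. Then
\[|\E X-\tr(AG)|\le\beta^2,\qquad|\Var X-v_G(A)|\le4\beta^2,\]
and $\E e^{|X-\E X|/s}\le6$ for all $s\ge4\max\big(1,\sqrt{\tr(A^2G)}\big)$.
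\end{lem}

\begin{proof}
Let $\bN=\bG+\bU$, so that $\norm{\bN}\le1$. Fix $|u|\le1/4$ and put $B=e^{uA}-I$, so that $\norm{B}\le1/3$. On one mode, comparing matrix elements in the Fock basis gives
\[e^{ua^\dagger a}=e^{-u}\int e^{(1-e^{-u})|z|^2}\,|z\rangle\langle z|\,\frac{d^2z}{\pi},\]
where $|z\rangle$ is a coherent state. Applying this in the eigenbasis of $A$ yields
\[\E e^{uX}=\det(e^{-uA})\;\E\exp\big(\tfrac12x^\top(I-e^{-u\bA})x\big),\]
where $x\sim\calN(m,I+\bN)$ is the heterodyne outcome. This Gaussian integral converges, and $I-(I-e^{-u\bA})(I+\bN)=e^{-u\bA}(I-\bB\bN)$. Evaluating it,
\begin{equation}\label{eq:mgf}
\ln\E e^{uX}=\sum_{k\ge1}\frac{\tr\big((\bB\bN)^k\big)}{2k}+\frac12m^\top(I-\bB\bN)^{-1}\bB m.
\end{equation}
The product of $\bU$ with any matrix that commutes with $\Omega$ has trace zero. So the term $k=1$ equals $\tr(BG)$, and differentiating at $u=0$ gives
\begin{align*}
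\E X&=\tr(AG)+\tfrac12m^\top\bA m,\\
\Var X&=v_G(A)+\tfrac12\tr(\bA\bU\bA\bU)+m^\top(\tfrac12\bA^2+\bA\bN\bA)m.
\end{align*}
These imply the first two claims.

For the third, note that $B\preceq uA+u^2A^2$ and $B^2\preceq4u^2A^2$. The terms $k\ge2$ of \eqref{eq:mgf} sum to at most
\[\tfrac12\norm{\bB\bN}_F^2\le\norm{\bB\bG}_F^2+\norm{\bB\bU}_F^2\le8u^2\tr(A^2G)+\beta^2,\]
and the last term is at most $\beta^2$. Hence $\ln\E e^{u(X-\E X)}\le9u^2\tr(A^2G)+3\beta^2$. This is at most $1$ for $u=\pm1/s$, and $2e\le6$.
\end{proof}

\section{Efficiently Learning Nearly Thermal States}\label{sec:cold}

In this section we handle the part of the problem that Gaussian measurements cannot.

\begin{thm}\label{thm:cold}
Let $\sigma$ be $\beta$-nearly thermal with occupation matrix $G$, and suppose that $\td(\rho,\sigma)\le\eps$ and $4\beta^2\le\eps$. There is an algorithm that, given $\eps$, uses $\poly(n,1/\eps,\log(1/\gamma))$ copies and time and outputs $0\preceq\tG\preceq I$. With probability $1-\gamma$,
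\[\norm{\tG-G}_{\calT(\tG)}\le C\eps L\qquad\text{and}\qquad\td(\tau_{\tG},\tau_G)\le C\eps L.\]
\end{thm}

The hypothesis allows $\beta$ to be as large as $\sqrt\eps/2$. This will keep the error of the first stage from being multiplied by another logarithm.

\subsection{A Semidefinite Relaxation}

We need to maximize a quadratic form over $\calT(G)$. The following lemma is proved in Section~\ref{sec:sdp}.

\begin{lem}\label{lem:sdp}
Given $0\preceq G\preceq I$ and a real quadratic form $q$ on Hermitian matrices, one can find in polynomial time, with probability $1-\gamma$, a matrix $A\in\calT(G)$ with $|q(A)|\ge\frac1{104}\max_{B\in\calT(G)}|q(B)|$.
\end{lem}

The algorithm maintains a product of projectors $F=\Pi_t\cdots\Pi_0$. Let $p_t=\tr(F\rho F^\dagger)$ and $\rho_F=F\rho F^\dagger/p_t$. To prepare $\rho_F$, apply the threshold measurements in order to a copy of $\rho$, and keep the copy if all of them accept. The constants $C_2,C_3$ below are fixed in Lemma~\ref{lem:tail}.

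\begin{Alg}[\textsc{FilterPhotons}]\label{alg:filter}
Set $M=\lceil20nL\rceil$, $\zeta=\eps/M^2$ and $F=\Pi_0=\one[\hat I\le M]$. Repeat:
\begin{enumerate}
\item Estimate the matrix $H\succeq0$ and the quadratic form $Q$ for which $\tr(AH)$ and $Q(A)$ are the mean and variance of $\hat A$ in $\rho_F$. Let $\tG$ be $H$ with its eigenvalues capped at $1$, and let $q=Q-v_{\tG}$.
\item Find $A\in\calT(\tG)$ by Lemma~\ref{lem:sdp}, and let $\lambda=|q(A)|$. If $\lambda\le C_2\eps L^2$, return $\tG$.
\item Let $\mu=\tr(AH)$, $s=4(1+C_3\sqrt{\eps\lambda})$ and $b(r)=17e^{-r/s}$. Measure $\hat A$ on fresh copies of $\rho_F$. Find $r\ge0$ such that the empirical frequency of $|\hat A-\mu|\ge r$ is at least $2\eps^{-2}b(r)+2\zeta$.
\item Replace $F$ by $\one[\,|\hat A-\mu|<r\,]\cdot F$.
\end{enumerate}
\end{Alg}

\noindent In Step 3 it suffices to try the observed values of $|\hat A-\mu|$, because $b$ is decreasing.

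\subsection{Deterministic Conditions}

We condition on the following events in every iteration.
\begin{enumerate}[label=(\Roman*)]
\item For all $\norm{A}\le1$, the numbers $\tr(AH)$ and $Q(A)$ are within $\eps$ of the mean and variance of $\hat A$ in $\rho_F$.
\item The algorithm of Lemma~\ref{lem:sdp} succeeds.
\item The frequencies in Step 3 are within $\zeta$ of the true probabilities, for all $r$ at once.
\end{enumerate}
Every $\Pi_i$ commutes with $\hat I$. So $\rho_F$ has at most $M$ photons, and the outcome of $\hat A$ is at most $M\norm{A}$ in absolute value. To obtain (I), measure $\hat A$ for each $A$ in a basis and for the pairwise sums of basis elements, apply Hoeffding's inequality, and project the estimate of $H$ onto the positive semidefinite cone. Condition (III) follows from the Dvoretzky--Kiefer--Wolfowitz inequality. Both need polynomially many copies of $\rho_F$.

The analysis maintains the invariant
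\begin{equation}\label{eq:inv}
\sum_{i=0}^t\tr\big(\sigma(I-\Pi_i)\big)\le\eps^2+\eps^2(p_0-p_t).
\end{equation}
It holds for $t=0$ by Lemma~\ref{lem:moments} with $A=I$ and $s=4\sqrt n$.

\begin{lem}\label{lem:gentle}
If \eqref{eq:inv} holds, then $p_t\ge1-5\eps$ and $\td(\rho_F,\sigma)\le5\eps$.
\end{lem}

\begin{proof}
Let $\phi=\sigma^{1/2}$. For a projector $\Pi$ and any $\psi$, the decomposition $\Pi\psi-\phi=\Pi(\psi-\phi)-(I-\Pi)\phi$ is orthogonal. Therefore $\norm{\Pi\psi-\phi}_F^2\le\norm{\psi-\phi}_F^2+\tr(\sigma(I-\Pi))$. By induction, $\norm{F\phi-\phi}_F^2\le2\eps^2$. It follows that
\[\norm{F\rho F^\dagger-\sigma}_1\le\norm{F(\rho-\sigma)F^\dagger}_1+2\norm{F\phi-\phi}_F\le5\eps.\]
Taking traces bounds $p_t$. Normalizing adds $1-p_t\le5\eps$ to the trace norm.
\end{proof}

\subsection{Identifiability}

We now show that small excess variance certifies an accurate estimate. We start with the standard one-dimensional statement.

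\begin{lem}\label{lem:oned}
Let the laws of $X$ and $Y$ be within total variation distance $5\eps$, with $\E e^{|X-\E X|/s}\le6$ and $\E Y^2<\infty$. Let $w=\Var Y-\Var X$. Then
\[w\ge-C\eps L^2s^2\qquad\text{and}\qquad|\E Y-\E X|\le C\Big(\eps Ls+\sqrt{\eps\max(w,0)}\Big).\]
\end{lem}

\begin{proof}
Assume $\E X=0$, and couple the variables so that $\Pr[X\ne Y]\le5\eps$. Let $x=\E[X^2\one_{X\ne Y}]$ and $y=\E[Y^2\one_{X\ne Y}]$. Splitting at $|X|=2Ls$ gives $x\le C\eps L^2s^2$. By Cauchy--Schwarz, $(\E Y)^2\le10\eps(x+y)$. Hence $w=y-x-(\E Y)^2\ge y/2-2x$. This proves the first claim. It also gives $y\le2w+4x$, which proves the second.
\end{proof}

Fix an iteration in which \eqref{eq:inv} holds. Write $\calT=\calT(\tG)$, $\delta=\norm{H-G}_\calT$ and $\lambda^*=\max_{A\in\calT}|q(A)|$.

\begin{lem}\label{lem:transfer}
We have $\norm{\tG-G}_\calT\le2\delta$. Every $A\in\calT$ satisfies
\[\tr(A^2G)\le1+2\delta\qquad\text{and}\qquad|v_{\tG}(A)-v_G(A)|\le6\delta+4\delta^2.\]
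\end{lem}

\begin{proof}
Since $\tG\preceq I$, the set $\calT$ contains the Frobenius unit ball, and so $\norm{\cdot}_F\le\norm{\cdot}_\calT$. Among matrices between $0$ and $I$, the one nearest to $H$ in Frobenius norm is $\tG$. Thus $\norm{H-\tG}_F\le\norm{H-G}_F\le\delta$. Let $P$ project onto the range of $H-\tG$. Then $P\preceq\tG$, so for $A\in\calT$,
\[|\tr(A(H-\tG))|\le\norm{AP}_F\,\delta\le\sqrt{\tr(A^2\tG)}\,\delta\le\delta.\]
This proves the first claim.

Let $\Delta=\tG-G$. Any $B$ with $0\preceq B\preceq A^2$ lies in $\calT$, because $B^2\preceq B\preceq A^2$. In particular $A^2$ and $AGA$ lie in $\calT$. The remaining claims follow from this, from the identity
\[v_{\tG}(A)-v_G(A)=\tr(A^2\Delta)+2\tr(AGA\Delta)+\tr(A\Delta A\Delta),\]
and from $|\tr(A\Delta A\Delta)|\le\norm{\Delta}_F^2\le4\delta^2$.
\end{proof}

For $A\in\calT$, let $X$ and $Y$ be the outcomes of $\hat A$ on $\sigma$ and on $\rho_F$, and let $w=\Var Y-\Var X$. By Lemmas~\ref{lem:moments}, \ref{lem:gentle} and \ref{lem:transfer}, we may apply Lemma~\ref{lem:oned} with any $s\ge4(1+\delta)$. The same lemmas and (I) give
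\begin{equation}\label{eq:compare}
|\E Y-\E X-\tr(A(H-G))|\le2\eps,\qquad|w-q(A)|\le2\eps+6\delta+4\delta^2.
\end{equation}

\begin{lem}\label{lem:ident}
For an absolute constant $C_1$, we have $\delta\le C_1(\eps L+\sqrt{\eps\lambda^*})$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:oned} and \eqref{eq:compare} to a matrix $A\in\calT$ that attains $\delta$. We get
\[\delta\le C\big(\eps L(1+\delta)+\sqrt{\eps\lambda^*}+\sqrt{\eps\delta}+\sqrt\eps\,\delta\big).\]
Now $C\sqrt{\eps\delta}\le\delta/4+C^2\eps$, and $C(\eps L+\sqrt\eps)\le1/4$ if $\eps_0$ is small. Rearranging finishes the proof.
\end{proof}

\subsection{Filtering}

\begin{lem}\label{lem:tail}
There are absolute constants $C_2,C_3$ for which the following holds. Suppose \eqref{eq:inv} holds and the algorithm reaches Step 3, and let $X,Y$ correspond to the matrix $A$ found in Step 2. Then $\Pr[|X-\mu|\ge r]\le b(r)$ for all $r\ge0$, and some $r\ge0$ satisfies
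\[\Pr[|Y-\mu|\ge r]\ge2\eps^{-2}b(r)+3\zeta.\]
\end{lem}

\begin{proof}
We have $\lambda^*\le104\lambda$ and $\lambda>C_2\eps L^2$, where we take $C_2\ge1$. Lemma~\ref{lem:ident} then gives $\delta\le C_3\sqrt{\eps\lambda}$ with $C_3=12C_1$. So the value $s$ in Step 3 is at least $4(1+\delta)$. Also $|\E X-\mu|\le\delta+\eps\le s$. The first claim follows from Lemma~\ref{lem:moments} and Markov's inequality.

Let $\theta>0$ be a small absolute constant. If we choose $C_2$ large and then $\eps_0$ small, each of $\eps$, $\delta$, $\delta^2$ and $\eps L^2s^2$ is at most $\theta\lambda$. By \eqref{eq:compare}, $|w|\ge\lambda/2$. Lemma~\ref{lem:oned} gives $w\ge-C\theta\lambda$, so in fact $w\ge\lambda/2$. Therefore
\[\frac\lambda4\le w-(\delta+\eps)^2\le\E(Y-\mu)^2-\E(X-\mu)^2=\int_0^\infty2r\big(\Pr[|Y-\mu|\ge r]-\Pr[|X-\mu|\ge r]\big)\,dr.\]
Suppose that no suitable $r$ exists. For $r\le3Ls$, bound the difference of probabilities by $5\eps$. For larger $r$, use the supposition and the fact that $|Y-\mu|\le3M$. The integral is then at most
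\[45\eps L^2s^2+68\eps^{-2}\cdot\eps^3(3L+1)s^2+27\zeta M^2\le C\theta\lambda.\]
This is a contradiction when $\theta$ is small.
\end{proof}

\subsection{From Test Functions to Trace Distance}

\begin{lem}\label{lem:distance}
If $0\preceq G,G'\preceq I$, then $\td(\tau_G,\tau_{G'})\le2\norm{G'-G}_{\calT(G)}$.
\end{lem}

\begin{proof}
Fix an observable $O$ with $\norm{O}\le1$, and let $f(G)=\tr(O\tau_G)$. We show that the gradient of $f$ is, up to a factor of $2$, a test function.

Put $K=G(I+G)^{-1}$. Then $\tau_G=\det(I-K)\,\Gamma(K)$, where $\Gamma(K)$ acts on the $k$-photon sector as $K^{\otimes k}$ restricted to symmetric tensors. This block has trace norm at most $\binom{n+k-1}{k}\norm{K}^k$, so $\Gamma$ is analytic in trace norm on $\norm{K}<1$. Let $B$ be the Hermitian gradient of $f$ at $G$. Thus $\tr(B\dot G)=\tr(O\dot\tau)$ in every direction $\dot G=(I+G)\dot K(I+G)$.

First take $\dot G=xx^\dagger$ with $|x|=1$. Then $\dot K\succeq0$, and hence $\dot\Gamma\succeq0$. We have $\dot\tau=\det(I-K)\dot\Gamma-\alpha\tau_G$, where
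\[\alpha=\tr((I-K)^{-1}\dot K)=x^\dagger(I+G)^{-1}x\le1.\]
Since $\tr\dot\tau=0$, both terms of $\dot\tau$ are positive operators of trace $\alpha$. So $|x^\dagger Bx|\le2$, and therefore $\norm{B}\le2$.

Next take $\dot K=\frac12(BK+KB)$. Then $\dot G=\frac12((I+G)BG+GB(I+G))$, so $\tr(B\dot G)=v_G(B)$. In this direction $\dot\tau=\frac12(Z\tau_G+\tau_GZ)$ with $Z=\hat B-\tr(\hat B\tau_G)$. Lemma~\ref{lem:moments} with $\beta=0$ gives $\norm{\dot\tau}_1\le\norm{Z\tau_G^{1/2}}_F=\sqrt{v_G(B)}$. Thus $v_G(B)\le\sqrt{v_G(B)}$, and so $\tr(B^2G)\le v_G(B)\le1$.

Finally, let $B_t$ be the gradient at $G_t=(1-t)G+tG'$. Since $G_t\succeq(1-t)G$, the matrix $B_t/\max(2,(1-t)^{-1/2})$ lies in $\calT(G)$. Integrating over $t\in[0,1]$ gives $|f(G')-f(G)|\le\frac52\norm{G'-G}_{\calT(G)}$. Now maximize over $O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cold}]
Suppose \eqref{eq:inv} holds and the algorithm reaches Step 3. By Lemma~\ref{lem:tail} and (III) it finds a threshold $r$. By (III) again, the new projector rejects $\rho_F$ with probability $\kappa\ge2\eps^{-2}b(r)+\zeta$. As $p_t\ge1/2$, we get $p_t-p_{t+1}=p_t\kappa\ge\kappa/2$. Hence
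\[\tr(\sigma(I-\Pi_{t+1}))\le b(r)\le\eps^2(p_t-p_{t+1}),\]
and \eqref{eq:inv} is preserved.

Each such iteration lowers $p_t$ by at least $\zeta/2$, so there are at most $2/\zeta$ of them. A copy of $\rho_F$ costs at most two copies of $\rho$ in expectation. A union bound over the iterations shows that (I)--(III) hold with probability $1-\gamma$ at polynomial cost.

At termination $\lambda^*\le104C_2\eps L^2$. Lemmas~\ref{lem:ident} and \ref{lem:transfer} give the first bound of the theorem, and Lemma~\ref{lem:distance} gives the second.
\end{proof}

\section{Learning Arbitrary Gaussian States}\label{sec:general}

We now prove the main result.

\begin{thm}\label{thm:main}
There is an algorithm that takes $E\ge4$, $\eta\in(0,1)$ and copies of any state $\rho$ on $n$ modes, and outputs the mean and covariance matrix of a Gaussian state $\tilde\sigma$. With probability at least $0.99$,
\[\td(\rho,\tilde\sigma)\le C\cdot\opt\cdot\ln(e/\opt)+\eta.\]
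It acts on one copy at a time, uses $\poly(n,1/\eta,\log\log E)$ copies, and runs in time $\poly(n,1/\eta,\log E)$.
\end{thm}

Fix $\sigma=\sigma(m,V)\in\calG_E$ attaining $\opt$. We may assume that $\opt\le\eps_0$. Otherwise every output meets the bound, and we stop any subroutine that exceeds its budget. Consider the grid $\eps_0,\eps_0/2,\eps_0/4,\dots$, ending at the first value below $(c\eta)^2$ for a small constant $c$. Let $\eps_*$ be the smallest grid value that is at least $\opt$, and let $L_*=\ln(1/\eps_*)$. It suffices to achieve error $C\eps_*L_*$.

\subsection{Adapting to the Unknown Distance}\label{sec:lepski}

We use Lepski's method \cite{Lep91}. Suppose a subroutine takes $\eps$ and returns a convex set $\calC_\eps$ that contains the true parameter whenever $\eps\ge\eps_*$. Run it for all grid values, treating a stopped run as returning the empty set. Output a point of $\bigcap_{\eps\ge\eps'}\calC_\eps$, for the smallest $\eps'$ at which we find one. Then $\eps'\le\eps_*$, so both the output and the truth lie in $\calC_{\eps_*}$.

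We apply this to two families of sets:
\begin{itemize}
\item For Fact~\ref{fact:robust}, $\calC_\eps$ consists of the pairs $(\mu,\Sigma)$ that satisfy its conclusion.
\item For Theorem~\ref{thm:cold}, $\calC_\eps$ consists of the matrices $0\preceq G'\preceq I$ with $\norm{G'-\tG}_{\calT(\tG)}\le C\eps L$.
\end{itemize}
Both have polynomial time separation oracles, the second by convex optimization over $\calT(\tG)$. Doubling $C$ leaves room for a small ball in the intersection, so the ellipsoid method applies.

In the first case the output is within $C\eps_*L_*$ of the true $(\mu,\Sigma)$ in the norms defined by $\Sigma$. In the second, two applications of Lemma~\ref{lem:distance} show that the output $G'$ has $\td(\tau_{G'},\tau_G)\le C\eps_*L_*$.

\subsection{Finding a Frame}

\begin{lem}\label{lem:frame}
With $O(\log\log E)$ rounds of Gaussian measurements one can find, with probability $0.999$, a Gaussian unitary and a matrix $D=\mathrm{diag}(\nu,\nu)\succ0$ with the following property. After the unitary is applied, the mean and covariance of $\sigma$ satisfy
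\begin{equation}\label{eq:frame}
\norm{V-D}_D\le\beta\quad\text{and}\quad|m|_D\le\beta,\qquad\text{where }\beta=C\eps_*L_*.
\end{equation}
\end{lem}

\begin{proof}
Let $S$ be symplectic and $P=SS^\top$. Apply $S^{-1}$, heterodyne, and multiply the outcome by $S$. On $\sigma$ this samples from $\calN(m,(V+P)/2)$. On $\rho$ it samples from a distribution within total variation distance $\eps_*$ of that one. By Fact~\ref{fact:robust} and Section~\ref{sec:lepski}, we obtain $m'$ and $W$ with
\begin{equation}\label{eq:round}
\norm{W-(V+P)}_{V+P}\le C\eps_*L_*,\qquad|m'-m|_{V+P}\le C\eps_*L_*.
\end{equation}

Suppose $P\preceq\kappa V$ with $\kappa\ge4$. Then $V\preceq2W\preceq3(V+P)\preceq4\kappa V$. Write $2W=S_1D_1S_1^\top$ in Williamson form, and let $V_1=S_1^{-1}VS_1^{-\top}$. This matrix is valid, and $D_1/(4\kappa)\preceq V_1\preceq D_1$. Hence $V_1\succeq\Omega V_1^{-1}\Omega^\top\succeq D_1^{-1}$. Averaging the two lower bounds,
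\[V_1\succeq\tfrac12\big(D_1/(4\kappa)+D_1^{-1}\big)\succeq I/(2\sqrt\kappa).\]
That is, $S_1S_1^\top\preceq2\sqrt\kappa\,V$. We use $S_1$ in the next round.

We can start from $S=I$ and $\kappa=E$, because $V\succeq\Omega V^{-1}\Omega^\top\succeq I/E$. After $j$ rounds $\kappa=4(E/4)^{2^{-j}}$, which is at most $5$ for some $j=O(\log\log E)$. All the covariance matrices that occur have condition number $\poly(E)$.

In one more round $V+P\preceq6V$, so \eqref{eq:round} bounds both $\norm{(W-P)-V}_V$ and $|m'-m|_V$ by $C\eps_*L_*$. In particular $W-P\succ0$. Write $W-P=S_2DS_2^\top$ in Williamson form, and take the unitary that implements $x\mapsto S_2^{-1}(x-m')$. The relative norms are invariant under this change of coordinates, and \eqref{eq:frame} follows.
\end{proof}

\subsection{Hot and Cold Modes}

From now on we work in this frame. Call mode $k$ \emph{hot} if $\nu_k\ge2$ and \emph{cold} otherwise, and mark the corresponding blocks by the subscripts $h$ and $c$. Decompose the cold block of $V$ as $V_c=I+2(\bG+\bU)$.

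\begin{lem}\label{lem:split}
Suppose \eqref{eq:frame} holds with $\beta\le1/10$. Then the marginal of $\sigma$ on the cold modes is $\beta$-nearly thermal with occupation matrix $G$, and
\[\td\big(\sigma,\ \sigma(0,D_h)\otimes\tau_G\big)\le7\beta.\]
\end{lem}

\begin{proof}
Let $V'=D_h\oplus(I+2\bG)$, which is the covariance matrix of $\sigma(0,D_h)\otimes\tau_G$, and let $\Delta=V-V'$. Split $\mathbb{C}^{2n}$ into the hot coordinates and the two eigenspaces of $i\Omega$ within the cold coordinates. Let $P_+$ and $P_-=\overline{P_+}$ project onto the latter two, with eigenvalues $+1$ and $-1$. The matrices $D$, $V'$ and $\Omega$ are block diagonal for this splitting.

The matrix $\Delta$ is obtained from $V-D$ by setting the $(+,+)$ and $(-,-)$ blocks to zero. Hence $\norm{\Delta}_D\le\beta$ and $\norm{V'-D}_D\le\beta$, and $V,V'\succeq D/2$. The cold block of $\Delta$ is $2\bU$, and $D_c\preceq2I$. So $\norm{\bU}_F\le\beta$, $V_c\preceq3I$ and $|m_c|^2\le2\beta^2$. This proves the first claim.

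For the second we would like to apply Fact~\ref{fact:fisher} along the segment from $V'$ to $V$. The Fisher information can blow up when modes are nearly pure, so we first add a little noise.

Let $Z=V'+i\Omega$. On the hot block $Z\succeq D/2$. On the $+$ block $Z\succeq I\succeq D/2$. On the $-$ block $Z\succeq0$. Thus $Z\succeq\frac12D(I-P_-)$. Take any $x\in\mathbb{C}^{2n}$ and let $y=(I-P_-)x$. As $P_-\Delta P_-=0$,
\[|x^\dagger\Delta x|=|2\operatorname{Re}y^\dagger\Delta x-y^\dagger\Delta y|\le(\tfrac18+\beta)\,y^\dagger Dy+8\,x^\dagger\Delta D^{-1}\Delta x\le\tfrac12x^\dagger Zx+8\,x^\dagger\Delta D^{-1}\Delta x.\]
For $\xi>0$ define $\Xi=8\Delta D^{-1}\Delta+\xi D$ and $V_t=V'+\Xi+t\Delta$. For all $t\in[0,1]$ we then have
\[V_t+i\Omega\succeq\tfrac14D(I-P_-)+\xi D\succ0.\]
Conjugating gives the same bound for $V_t-i\Omega$, with $P_+$ in place of $P_-$.

Let $B$ be real symmetric and $B'=D^{1/2}BD^{1/2}$. The last two bounds imply
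\[\tr\big(B(V_t+i\Omega)B(V_t-i\Omega)\big)\ge\tfrac1{16}\norm{(I-P_-)B'(I-P_+)}_F^2.\]
The matrix $(I-P_-)B'(I-P_+)$ and its adjoint together contain every block of $B'$ except $(+,+)$ and $(-,-)$. Those two blocks of $\Delta$ vanish, so
\[|\tr(B\Delta)|\le\sqrt2\,\beta\,\norm{(I-P_-)B'(I-P_+)}_F.\]
Hence $J_t\le16\beta^2$, and Fact~\ref{fact:fisher} gives $\td(\sigma(0,V'+\Xi),\sigma(0,V+\Xi))\le2\beta$.

It remains to remove the noise and the mean. Both $\tr(V^{-1}\Xi)$ and $\tr(V'^{-1}\Xi)$ are at most $2\tr(D^{-1}\Xi)\le16\beta^2+4n\xi$. By \eqref{eq:shift}, removing $\Xi$ costs at most $2\beta$ at each end as $\xi\to0$, and removing $m$ costs at most $\beta$. The total is $7\beta$.
\end{proof}

\subsection{Putting the Stages Together}

\begin{Alg}[\textsc{LearnGaussian}]\leavevmode
\begin{enumerate}
\item Find the Gaussian unitary and the matrix $D$ of Lemma~\ref{lem:frame}.
\item Apply the unitary to each further copy and discard the hot modes. Run \textsc{FilterPhotons} on what remains, for every grid value of $\eps$. Combine the results into one matrix $G'$ as in Section~\ref{sec:lepski}.
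\item Output $\sigma(0,D_h)\otimes\tau_{G'}$, mapped back to the original frame.
\end{enumerate}
\end{Alg}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cold marginals of $\rho$ and $\sigma$ are within trace distance $\eps_*$. By Lemma~\ref{lem:split}, the latter is $\beta$-nearly thermal with $\beta=C\eps_*L_*$. For small $\eps_0$ we have $4\beta^2\le\eps_*$, so Theorem~\ref{thm:cold} applies to every grid value $\eps\ge\eps_*$. Section~\ref{sec:lepski} then gives $\td(\tau_{G'},\tau_G)\le C\eps_*L_*$. By Lemma~\ref{lem:split} and the triangle inequality,
\[\td(\rho,\tilde\sigma)\le\eps_*+7\beta+C\eps_*L_*\le C\eps_*L_*.\]
There are $O(\log\log E\cdot\log(2/\eta))$ calls to subroutines, each with $1/\eps\le\poly(2/\eta)$. We set their failure probabilities so that a union bound applies.
\end{proof}

\begin{remark}\label{rem:classical}
The classical problem reduces to ours. Suppose we have samples $x\in\R^{2n}$ from a distribution within $\eps$ of $\calN(0,\Sigma)$, where $I/2\preceq\Sigma\preceq2I$. Prepare the coherent states $\sigma(\Lambda x,I)$. These are copies of a state within $\eps$ of $\sigma(0,I+2\Lambda^2\Sigma)$. The heterodyne distribution of that state, rescaled by $1/\Lambda$, is $\calN(0,\Sigma+\Lambda^{-2}I)$, which is $\eta$-close to $\calN(0,\Sigma)$ for $\Lambda=\poly(n/\eta)$. So a tomography algorithm with error $o(\opt\log(1/\opt))$ would learn $\calN(0,\Sigma)$ to error $o(\eps\log(1/\eps))$. Statistical query algorithms need superpolynomial resources for this \cite{DKS17}. We regard this as evidence that our error is optimal, not as a proof.
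\end{remark}

\section{Optimizing over Test Matrices}\label{sec:sdp}

In this section we prove Lemma~\ref{lem:sdp}. Call a finitely supported random Hermitian matrix $A$ \emph{feasible} if
\[\E A^2\preceq I\qquad\text{and}\qquad\E\tr(A^2G)\le1.\]
Let $\omega$ be the supremum of $|\E q(A)|$ over feasible $A$. Every fixed $A\in\calT(G)$ is feasible, so $\omega\ge\max_{\calT(G)}|q|$.

The constraints and the objective are linear in the second moment matrix of $A$, so $\omega$ is the larger of the values of two semidefinite programs. Moreover $\omega$ is at least the largest value of $|q|$ on the Frobenius unit ball. We can therefore solve these programs to small relative error in polynomial time. Factoring the solution gives Hermitian matrices $A_1,\dots,A_r$ with
\[\sum_kA_k^2\preceq I,\qquad\sum_k\tr(A_k^2G)\le1,\qquad\Big|\sum_kq(A_k)\Big|\ge0.9\,\omega.\]
Let $A=\sum_k\xi_kA_k$, with independent uniform signs $\xi_k$. This matrix is feasible, but its operator norm can grow with $n$. Following \cite{NRV14}, let $A^\circ$ be $A$ with its eigenvalues clipped to $[-5,5]$, and let $A^\bullet=A-A^\circ$. The point is that clipping leaves a remainder that is small for both constraints at once.

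\begin{lem}\label{lem:clip}
Both $A^\circ$ and $10A^\bullet$ are feasible.
\end{lem}

\begin{proof}
The first claim holds because $(A^\circ)^2\preceq A^2$. For the second, take any vector $x$ and expand $A^2x$ in the signs:
\[\E|A^2x|^2=\Big|\sum_kA_k(A_kx)\Big|^2+\sum_{k<l}|(A_kA_l+A_lA_k)x|^2\le3\sum_k|A_kx|^2.\]
Here we used $\sum_kA_k^2\preceq I$ in both terms. Thus $\E A^4\preceq3\E A^2$. Since $|u|-5\le u^2/20$ for all real $u$, we have $(A^\bullet)^2\preceq A^4/400$. Hence $\E(10A^\bullet)^2\preceq\frac34\E A^2$, which implies both constraints.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sdp}]
Assume $\omega>0$, and write $q(\cdot,\cdot)$ for the symmetric bilinear form of $q$. If $B$ and $B'$ are jointly distributed and both feasible, then $(B\pm B')/2$ are feasible too. By polarization, $|\E q(B,B')|\le2\omega$. Now
\[q(A)-q(A^\circ)=q(A^\bullet,A)+q(A^\bullet,A^\circ),\]
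so Lemma~\ref{lem:clip} gives $|\E q(A^\circ)|\ge0.9\,\omega-0.4\,\omega=\omega/2$.

Let $Z=\max(25,\tr(A^2G))$. Then $A^\circ/\sqrt Z\in\calT(G)$ always, and so $|q(A^\circ)|\le\omega Z$. We have $\E Z\le26$. Khintchine's inequality in Hilbert space gives $\E\norm{AG^{1/2}}_F^4\le3$, so $\E Z^2\le628$. Let $\alpha$ be the probability that $|q(A^\circ)|\ge\omega Z/104$. By Cauchy--Schwarz,
\[\frac\omega2\le\E|q(A^\circ)|\le\frac{26}{104}\,\omega+\omega\sqrt{628\,\alpha}.\]
So $\alpha$ is at least an absolute constant. Draw $O(\log(1/\gamma))$ independent sign vectors, and return the best of the matrices $A^\circ/\sqrt Z$.
\end{proof}

\section{A Lower Bound for Gaussian Protocols}\label{sec:lower}

A \emph{Gaussian protocol} may prepare Gaussian ancillas, apply Gaussian unitaries jointly to any copies and ancillas, and measure modes by homodyne or heterodyne detection. Measured modes are discarded. Every choice may depend on earlier outcomes.

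\begin{thm}\label{thm:lower}
Let $\eps\le1/20$ and $\ell=\lfloor(\eps^2n/100)^{1/3}\rfloor\ge1$. Suppose a Gaussian protocol outputs a state at trace distance less than $1/5$ from $\rho$, with probability $2/3$, for every $\rho$ within trace distance $\eps$ of $\calG_4$. Then it uses at least $2^\ell/3$ copies.
\end{thm}

\begin{proof}
Let $\theta_x=\sigma(0,(1+2x/n)I)$ be the thermal state with $x$ photons on average. Both $\theta_0$ and $\theta_1$ lie in $\calG_4$, and $\td(\theta_0,\theta_1)=1-(1+1/n)^{-n}\ge1/2$. We construct states close to these two whose Wigner functions are almost equal.

Let $\Lambda=\ell^2/\eps$. By the Markov brothers' inequality, every polynomial $f$ of degree at most $\ell$ satisfies
\[|f(1)-f(0)|\le\frac{2\ell^2}{\Lambda}\max_{[0,\Lambda]}|f|=2\eps\max_{[0,\Lambda]}|f|.\]
By the Hahn--Banach theorem there is a signed measure $\nu=\nu_+-\nu_-$ on $[0,\Lambda]$, of total mass $|\nu|\le2\eps$, with $\int f\,d\nu=f(1)-f(0)$ for all such $f$. Taking $f=1$ shows that $\nu_+$ and $\nu_-$ have the same mass $w\le\eps$. So the probability measures
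\[\pi_0=\frac{\delta_0+\nu_+}{1+w},\qquad\pi_1=\frac{\delta_1+\nu_-}{1+w}\]
agree in their first $\ell$ moments. Let $\rho_j=\int\theta_x\,d\pi_j(x)$. Then $\td(\rho_j,\theta_j)\le\eps$. On input $\rho_j$, a successful output is at distance less than $1/4$ from $\theta_j$, and so it determines $j$.

The Wigner function of $\theta_x$ is the density of $\calN(0,\frac12(1+2x/n)I)$ on $\R^{2n}$. Let $g_x$ be its ratio to the Wigner function of the vacuum. A Gaussian integral shows that, under the vacuum distribution, $\E[g_xg_y]=(1-4xy/n^2)^{-n}$ for $x,y\le\Lambda<n/2$. Expanding in powers of $xy$,
\begin{align*}
\E\Big(\int g_x\,d(\pi_0-\pi_1)\Big)^2&=\sum_{k>\ell}\binom{n+k-1}{k}\Big(\int(2x/n)^k\,d(\pi_0-\pi_1)\Big)^2\\
&\le4\sum_{k>\ell}\Big(\frac{2en}{\ell}\cdot\frac{4\Lambda^2}{n^2}\Big)^k\le4\sum_{k>\ell}4^{-k}.
\end{align*}
The last step uses $8e\ell^3/(\eps^2n)\le1/4$. By Cauchy--Schwarz, the Wigner functions of $\rho_0$ and $\rho_1$ are probability densities at total variation distance at most $2^{-\ell}$.

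On inputs with nonnegative Wigner function, a Gaussian protocol can be simulated from one phase-space sample per copy \cite{ME12}. Indeed, ancillas are sampled from their own Wigner functions, Gaussian unitaries move points affinely, and homodyne detection reads off a coordinate. Heterodyne detection is a combination of these. With $N$ copies, the transcripts on $\rho_0$ and $\rho_1$ are therefore within total variation distance $N2^{-\ell}$. To determine $j$ with probability $2/3$, this must be at least $1/3$.
\end{proof}

\end{document}
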